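# Quadratic twists of rank zero along polynomials of arbitrary degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/\mathbb Q$ be an elliptic curve with no rational point of order two. Let $f$ be a squarefree polynomial, of any degree, with at least one rational root and at most two irrational roots. We prove that the quadratic twist of $E$ by $f(t)$ has rank zero for infinitely many $t\in\mathbb Q$, and that such $t$ approximate every parameter of root number $+1$. The descent requires all prime factors of several linear forms and one quadratic form to lie in a non-abelian Chebotarev set. We construct such values using Gowers norms, but no inverse theorem.

## 1. Introduction

Given an elliptic curve $E/\mathbb Q$ and a polynomial $f$, must some twist of $E$ by a value of $f$ have only finitely many rational points? For $f(t)=t$ the answer has long been known to be yes. Indeed, Smith [Smi] has determined the distribution of $2^\infty$-Selmer coranks in the full twist family, and a recent preprint [OAI] deduces Goldfeld's conjecture. When $f$ has large degree its values form a thin set, about which these statistical results say nothing.

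Write $E^d$ for the quadratic twist by $d$, put $E_t=E^{f(t)}$, and let $W(\cdot)$ denote the root number. Rohrlich [Roh] studied the variation of $W(E_t)$. The following is a weak form of a conjecture of Silverman [Sil].

**Conjecture 1.1.** *Let $f\in\mathbb Q[t]$ be squarefree and nonconstant. Suppose that $E^f$ has rank zero over $\mathbb Q(t)$ and that $W(E_{t_0})=+1$ for some $t_0$. Then $E_t(\mathbb Q)$ is finite for infinitely many $t\in\mathbb Q$.*

Moments of $L$-functions have been computed in such families in very small degree; see Munshi [Mun] for $f=t^2+1$. If $y^2=f(t)$ is an elliptic curve $E'$, Goldfeld's conjecture supplies fibres of rank zero whenever some $d$ has $W(E^d)=+1$ and $W(E'^d)=-1$. That argument gives poor control of the height of $t$, and has no analogue in degree five or more.

Another approach combines descent with prime values of forms. Koymans and Pagano [KP] and Zywina [Zy1, Zy2] determine ranks in this way, using the theorem of Green, Tao and Ziegler [GT, GTZ] and its relatives. Achenjang and Woo [AW], extending Green and Sawhney [GS], allow one definite quadratic form in addition to the linear forms. These descents use rational $2$-torsion, so that the conditions on the primes are congruences. A typical elliptic curve has no such torsion, and the relevant conditions then live in an $S_3$-extension.

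We treat every curve without rational $2$-torsion.

**Theorem A.** *Let $E/\mathbb Q$ be an elliptic curve with $E(\mathbb Q)[2]=0$. Let $f\in\mathbb Q[t]$ be squarefree, with at least one rational root and at most two irrational roots. Let $\rho\in\{0,1\}$.*

1. *There is $t_0\in\mathbb Q$ with $f(t_0)\ne0$ and $W(E_{t_0})=(-1)^\rho$.*
2. *Fix any such $t_0$, a finite set of places $\Sigma$, and $\varepsilon>0$. There are a constant $C$ and arbitrarily large $X$ for which at least $X^2/(\log X)^C$ rationals $t$ of height at most $X$ satisfy*
$$\dim_{\mathbb F_2}\operatorname{Sel}_2(E_t)=\rho\qquad\text{and}\qquad |t-t_0|_v<\varepsilon\quad(v\in\Sigma).$$

*The resulting values $f(t)$ represent infinitely many square classes. In particular, Conjecture 1.1 holds for $E$ and $f$.*

There are $O(X^2)$ rationals of height at most $X$, so the exponent is sharp. As an example, for every $n\ge1$ the surface
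$$(t^2+1)(t-1)(t-2)\cdots(t-n)\,y^2=x^3-x+1$$
has infinitely many fibres of rank zero.

**Remark 1.2.** By the $2$-converse theorem stated in [OAI], the fibres in Theorem A have analytic and algebraic rank exactly $\rho$. Our proofs do not use that preprint. We do not prove Conjecture 1.1 for curves with rational $2$-torsion or for polynomials with more than two irrational roots, and we do not obtain a positive proportion of $t$.

The analytic input is the following.

**Theorem B** (special case of Theorem 2.2)**.** *Let $L_1,\dots,L_k$, with $k\geq2$, be pairwise non-proportional binary linear forms over $\mathbb Q$. Let $Q$ be an irreducible binary quadratic form with splitting field $K$. Let $L/\mathbb Q$ be a finite Galois extension containing $K$, let $\sigma\in\operatorname{Gal}(L/K)$, and let $\mathcal P$ be the set of primes with Frobenius conjugate to $\sigma^{\pm1}$. Suppose that none of the forms vanishes at $\mathbf x_0\in\mathbb Z^2$. Then for infinitely many $\mathbf x\in\mathbb Z^2$, each $L_i(\mathbf x)/L_i(\mathbf x_0)$ is a product of $2k$ primes of $\mathcal P$, and $Q(\mathbf x)/Q(\mathbf x_0)$ is a product of four primes of $\mathcal P$.*

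The theorems of [GS, AW] produce primes, but do not prescribe a non-abelian Frobenius. Matthiesen's work [Mat] on multiplicative functions allows such conditions for linear forms, and should give a qualitative form of Theorem A when $f$ splits completely. It does not allow a quadratic form.

---

## Part 1. Values of forms with prime factors in a Chebotarev set

## 2. Statement and outline of the proof

**Setup 2.1.** Let $K$ be a quadratic field, real or imaginary, with ring of integers $\mathcal O$, norm $\operatorname{Nm}$ and quadratic character $\chi_K$. Let $L\supset K$ be finite and Galois over $\mathbb Q$, and let $\sigma\in\operatorname{Gal}(L/K)$. Let $\mathcal P^\pm$ be the set of primes unramified in $L$ with Frobenius conjugate to $\sigma^{\pm1}$, and put $\mathcal P=\mathcal P^+\cup\mathcal P^-$. Fix a positive integer $M_0$ divisible by the finite conductors of all abelian subextensions of $L/\mathbb Q$ and of $L/K$.

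Let $\ell_1,\dots,\ell_k:K\to\mathbb Q$, with $k\ge2$, be pairwise non-proportional linear forms. Call a prime $p$ *good* if:

- $p>2k+1$ and $p\nmid M_0\operatorname{disc}K$;
- the $\ell_i$ are $p$-integral on $\mathcal O$ and remain pairwise non-proportional on $\mathcal O/p$;
- every nonzero element of $\mathcal O/p$ killed by some $\ell_i$ is a unit.

All but finitely many primes are good. Let $S$ be a finite set of primes containing the others.

Let $z_0\in\mathcal O$ be coprime to $S$, with $z_0\equiv1\pmod{M_0}$. Assume that each $\ell_i(z_0)$ is an integer coprime to $S$ and congruent to $1$ modulo $M_0$. Let $M$ be a positive integer whose prime factors lie in $S$. Finally, let $\mathcal C\subset(K\otimes\mathbb R)^\times$ be a nonempty open cone of totally positive elements on which every $\ell_i$ is positive. Total positivity is vacuous when $K$ is imaginary.

Implied constants may depend on all of these data.

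**Theorem 2.2.** *There are a constant $C$ and arbitrarily large $X$ for which at least $X^2/(\log X)^C$ elements $z\in\mathcal O\cap\mathcal C$ have the following properties.*

1. *We have $z\equiv z_0\pmod M$, and no rational prime divides $z$.*
2. *Each $\ell_i(z)\asymp X$ is a product of $2k$ distinct primes of $\mathcal P$.*
3. *$\operatorname{Nm}(z)$ is a product of four primes of $\mathcal P$.*
4. *The integers $\ell_1(z),\dots,\ell_k(z),\operatorname{Nm}(z)$ are pairwise coprime.*

After enlarging $M$, we may assume that it is divisible by $M_0$ and by every prime of $S$. We may also assume that every $z\equiv z_0\pmod M$ satisfies the hypotheses imposed on $z_0$.

We count products $z=ab$ with $a$ very small, weighted by $\prod_i g(\ell_i(z))$. Here $g$ is supported on products of one large prime and several small primes of widely separated sizes. Replacing the large prime by a rough number gives a model $g_0$, for which the count is a sieve problem (§5).

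As in the Type II estimates of [GS, AW], Cauchy–Schwarz in $b$ bounds the error by a Gowers norm of $g-g_0$ (§7). Since $a$ is so small, no concatenation theorem is needed.

The main step is to bound this Gowers norm (§6). Each small prime factor reduces its order by one, until only a Fourier estimate remains. The reduction begins with the Cauchy–Schwarz step of Kátai [Kát] and Bourgain–Sarnak–Ziegler [BSZ], which Frantzikinakis and Host [FH] combined with the inverse theorem. We instead produce a linear system of smaller true complexity and apply a theorem of Manners [Man]. The general strategy of lowering the degree of a norm is due to Peluse [Pel].

## 3. Notation and background

We write $e(x)=e^{2\pi ix}$. The letter $c$ denotes a small positive constant, which may change from line to line.

### 3.1. Gowers norms

For a large prime $P$ and a real function $h$ on $\mathbb F_P$, put
$$\|h\|_{U^s}^{2^s}=\mathbb E_{n,y_1,\dots,y_s\in\mathbb F_P}\prod_{\omega\in\{0,1\}^s}h(n+\omega\cdot y).$$
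For complex functions one inserts the usual conjugates. These norms increase with $s$. For $s\geq2$ they are invariant under translation and under multiplication by additive characters.

Given linear forms $\phi_1,\dots,\phi_J$ on $\mathbb F_P^d$ and $1$-bounded functions $h_j$, put
$$T=\mathbb E_x\prod_{j=1}^J h_j(\phi_j(x)).$$

**Lemma 3.1** ([GT]; see [GW, Theorem 2.3])**.** *If the $\phi_j$ are pairwise non-proportional, then $|T|\le\min_j\|h_j\|_{U^{J-1}}$.*

**Theorem 3.2** ([Man, Theorem 1.1.5])**.** *Let $P$ be large in terms of $J$ and $s$. Suppose that the $\phi_j$ have integer coefficients of absolute value at most $H\geq 10$, and that $\phi_1^s,\dots,\phi_J^s$ are linearly independent over $\mathbb F_P$. Then*
$$|T|\le\min_j\|h_j\|_{U^s}^{\gamma},\qquad \gamma=(\log H)^{-O_J(1)}.$$

**Remark 3.3.** The indicator of an interval in $\mathbb F_P$ is a combination of additive characters whose coefficients have $\ell^1$-norm $O(\log P)$. If a variable is a linear combination of the $\phi_j$, a character of that variable can be absorbed into the $h_j$. In both results, when the norm has order at least two, we may therefore restrict such a variable to an interval at the cost of a factor $O(\log P)$.

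### 3.2. Primes

All Hecke characters are unitary and trivial on the diagonal $\mathbb R_{>0}$. Put $\mathcal P_{\mathbb Q}^\pm=\mathcal P^\pm$. Let $\mathcal P_K^\pm$ consist of the degree one primes of $K$, above primes unramified in $L$, whose Frobenius class in $\operatorname{Gal}(L/K)$ contains $\sigma^{\pm1}$. Their norms lie in $\mathcal P^\pm$.

Let $F\in\{\mathbb Q,K\}$ and let $\xi$ be a Hecke character of $F$. If $\xi$ comes from a character of $\operatorname{Gal}(L/F)$, then $\xi(\sigma)$ has its usual meaning. Otherwise we set $\xi(\sigma)=0$.

We avoid exceptional zeros by choosing the scale, as in Maier [Mai].

**Lemma 3.4.** *There are constants $\kappa_F>0$ and arbitrarily large $X$ such that*
$$\sum_{\mathfrak p\in\mathcal P_F^+,\ \operatorname{Nm}\mathfrak p\le Y}\xi(\mathfrak p)\log\operatorname{Nm}\mathfrak p=\kappa_F\,\xi(\sigma)Y+O\big(Ye^{-c\sqrt{\log X}}\big)$$
*for both fields $F$, all $Y\in[X^{1/2},X^2]$, and all $\xi$ of analytic conductor at most $\exp((\log X)^{2/5})$. For fixed $\xi$, the formula holds with error $o(Y)$ as $Y\to\infty$.*

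*Proof.* Let $F'$ be the fixed field of $\sigma$, and let $Z$ be the centralizer of $\sigma$ in $\operatorname{Gal}(L/F)$. By Deuring's reduction to the cyclic case, the sum equals
$$\frac1{|Z|}\sum_{\psi}\overline{\psi(\sigma)}\sum_{\operatorname{Nm}\mathfrak P\le Y}\psi(\mathfrak P)\,\xi(N_{F'/F}\mathfrak P)\log\operatorname{Nm}\mathfrak P+O(Y^{2/3}).$$
Here $\psi$ runs over the characters of $\operatorname{Gal}(L/F')$ and $\mathfrak P$ over the primes of $F'$. The character $\psi\cdot(\xi\circ N_{F'/F})$ is trivial for some $\psi$ exactly when $\xi$ comes from $\operatorname{Gal}(L/F)$. In that case $\overline{\psi(\sigma)}=\xi(\sigma)$.

Put $H=\exp\sqrt{\log X}$. All the characters of $F'$ above have analytic conductor at most $H$. The prime number theorem for Hecke characters [IK, Theorems 5.10, 5.13 and §5.10] gives the claim with $\kappa_F=1/|Z|$, apart from terms $O(Y^\beta)$ arising from exceptional zeros of real characters.

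By the Landau–Page theorem for $F'$ [Wei, Theorem 1.9], there is $c_1>0$ with the following property. For every large $H$, the primitive real characters of conductor at most $H$ have in total at most one real zero exceeding $1-c_1/\log H$.

Suppose that for some $H_0$ there is such a zero $\beta>1-c_1/(2\log H_0)$. Define $H>H_0$ by $\beta=1-c_1/(2\log H)$. By uniqueness, no real character of conductor at most $H$ has a larger zero. Hence there are arbitrarily large $H$ for which all these zeros are at most $1-c_1/(2\log H)$. For the corresponding $X$, the exceptional terms are absorbed by the error. ∎

From now on $X$ is one of these scales.

Fix $\mathfrak q\in\mathcal P_K^-$ of norm $q\notin S$. A *cutoff* is a nonzero smooth function $\varphi:(K\otimes\mathbb R)^\times/\mathbb R_{>0}\to[0,1]$ with compact support consisting of totally positive elements. For $z\in\mathcal O$, define
$$\Lambda_\varphi(z)=\begin{cases}\varphi(z)\log\operatorname{Nm}\mathfrak p&\text{if }(z)=\mathfrak p\mathfrak q\text{ with }\mathfrak p\in\mathcal P_K^+,\\0&\text{otherwise.}\end{cases}$$

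**Lemma 3.5.** *For each cutoff $\varphi$ there is $\kappa_\varphi>0$ with the following property. Let $m\le\exp((\log X)^{1/3})$ be a multiple of $M_0$ coprime to $q$. Let $x\in(\mathcal O/m)^\times$ satisfy $x\equiv1\pmod{M_0}$. Then, for $X\le Y\le X^2$,*
$$\sum_{\substack{z\equiv x\ (m)\\ \operatorname{Nm}z\le Y}}\Lambda_\varphi(z)=\frac{\kappa_\varphi Y}{|(\mathcal O/m)^\times|}+O\big(Ye^{-(\log X)^{3/8}}\big).$$
*For fixed $m$, the formula holds with error $o(Y)$ as $Y\to\infty$.*

*Proof.* The quotient of $(\mathcal O/m)^\times\times\big((K\otimes\mathbb R)^\times/\mathbb R_{>0}\big)$ by $\mathcal O^\times$ is compact. Expand in characters of this group, and detect principal ideals with class group characters. For $\mathfrak a$ coprime to $m$, this gives
$$\sum_{\substack{(z)=\mathfrak a\\ z\equiv x\ (m)}}\varphi(z)=\sum_\xi c_\xi\,\xi(\mathfrak a),\qquad c_\xi=\frac{\overline{\xi_m(x)}}{|(\mathcal O/m)^\times|}\int\varphi\,\overline{\xi_\infty}.$$
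Here $\xi$ runs over the Hecke characters modulo $m$, and $\xi((z))=\xi_m(z)\xi_\infty(z)$. The Haar measure is normalized in a way that depends only on $K$.

There are $O(|(\mathcal O/m)^\times|)$ characters whose archimedean frequency lies in a given unit interval. Since $\varphi$ is smooth, $\sum|c_\xi|\ll1$, and the frequencies larger than $H$ contribute $O(1/H)$ to this sum. Take $H=\exp((\log X)^{3/8})$, set $\mathfrak a=\mathfrak p\mathfrak q$, and apply Lemma 3.4 to the remaining characters.

Main terms arise only from characters of $\operatorname{Gal}(L/K)$. Each of these satisfies $\xi(\sigma)\xi(\mathfrak q)=1$ and $\xi_m(x)=1$, and has $\xi_\infty=1$ on the support of $\varphi$. They therefore all contribute the same positive amount. The assertion for fixed $m$ follows by dominated convergence. ∎

## 4. Splitting the count

### 4.1. The large prime and its model

Put
$$w=\exp((\log X)^{1/4}),\qquad V=\prod_{p\le w}(1-1/p).$$
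Call a positive integer *rough* if it has no prime factor $p\le w$. Choose $c_0\in(\mathbb Z/M_0)^\times$ whose action on $\mathbb Q(\zeta_{M_0})$ agrees with $\sigma$ on $L\cap\mathbb Q(\zeta_{M_0})$. With $\kappa=\kappa_{\mathbb Q}[L\cap\mathbb Q^{\rm ab}:\mathbb Q]$, define
$$\theta(n)=(\log n)\,1_{n\in\mathcal P^+}1_{n\equiv c_0\,(M_0)},\qquad \theta_0(n)=\kappa V^{-1}\,1_{n\text{ rough}}\,1_{n\equiv c_0\,(M_0)}.$$
For $m\le\sqrt w$, every $b$, and every $Y\le X$, we have
$$\sum_{\substack{n\le Y\\ n\equiv b\ (m)}}(\theta-\theta_0)(n)\ll Xe^{-c\sqrt{\log X}}.\tag{4.1}$$
To see this, we may suppose that $Y\ge X^{1/2}$, and we split into classes modulo $M_0m$. On a reduced class congruent to $c_0$ modulo $M_0$, both sums have main term $\kappa Y/|(\mathbb Z/M_0m)^\times|$. For $\theta$ this follows from Lemma 3.4. For $\theta_0$ it follows from the fundamental lemma of the sieve [IK, Lemma 6.3] at level $X^{1/4}$. The other classes contribute $O(\log X)$.

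### 4.2. The small primes

Let $r=2k-1$, and let $B$ be a large constant depending on $k$. Define $A$ and $U_1>\dots>U_r>A$ by
$$\log A=(\log\log X)^2,\qquad \log U_r=(\log A)^B,\qquad\log U_{j-1}=(\log U_j)^B.$$
Thus $A$ exceeds every fixed power of $\log X$, while $U_1=w^{o(1)}$.

For odd $j$, let $\mathcal U_j$ be the set of primes of $\mathcal P^-$ in $(U_j,2U_j]$ congruent to $c_0^{-1}$ modulo $M_0$. For even $j$, use $\mathcal P^+$ and $c_0$ instead. Chebotarev's theorem gives $\sum_{u\in\mathcal U_j}1/u\gg1/\log U_j$. Since $r$ is odd, every product $u_1\cdots u_r$ with $u_j\in\mathcal U_j$ is congruent to $c_0^{-1}$.

For $1\le n\le X$, set
$$g(n)=\sum_{\substack{n=u_1\cdots u_rm\\u_j\in\mathcal U_j}}\theta(m),\qquad g_0(n)=\sum_{\substack{n=u_1\cdots u_rm\\u_j\in\mathcal U_j}}\theta_0(m),$$
and extend both functions by zero. They take values in $[0,(\log X)^{r+1}]$.

### 4.3. The weight on $\mathcal O$

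Choose cutoffs $\varphi_1,\varphi_2$ such that the product of their supports lies in $\mathcal C/\mathbb R_{>0}$. Put
$$\mathcal A=\{a\in\mathcal O:\ a\equiv1\ (M),\ \ A^2<\operatorname{Nm}a\le4A^2,\ \ \Lambda_{\varphi_1}(a)>0\}.$$
Its elements have size $O(A)$. By Lemma 3.5 with fixed modulus,
$$A^2/\log A\ll|\mathcal A|\ll A^2.$$
Let $Y=\eta(X/A)^2$, and put
$$\beta(b)=\Lambda_{\varphi_2}(b)\,1_{b\equiv z_0\,(M)}\,1_{Y/2<\operatorname{Nm}b\le Y}.$$
We fix $\eta>0$ so small that $X\ll\ell_i(ab)\le X$ whenever $a\in\mathcal A$ and $\beta(b)>0$. For such a pair,
$$(ab)=\mathfrak p_a\mathfrak p_b\mathfrak q^2,\tag{4.2}$$
where the three prime ideals lie over distinct split primes. In particular, no rational prime divides $ab$.

Define
$$\mathcal S(g_1,\dots,g_k)=\sum_{a\in\mathcal A}\sum_b\beta(b)\prod_{i=1}^kg_i(\ell_i(ab)).$$

**Proposition 4.1.** *We have $\mathcal S(g_0,\dots,g_0)\gg X^2/\log X$.*

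**Proposition 4.2.** *If one of $g_1,\dots,g_k$ is $g-g_0$ and the others belong to $\{g,g_0\}$, then*
$$\mathcal S(g_1,\dots,g_k)\ll X^2A^{-1/2}.$$

*Proof of Theorem 2.2, given the propositions.* Replacing $g_0$ by $g$ one factor at a time gives $\mathcal S(g,\dots,g)\gg X^2/\log X$. By (4.2) and the compact support of $\varphi_1$, each $z$ arises from $O(1)$ pairs $(a,b)$. Each pair has weight $(\log X)^{O(1)}$, so we obtain the required number of elements $z$.

Properties (1)–(3) hold by construction. For (4), no prime of $S$ divides any of the values. Modulo a prime outside $S$, the element $z$ is nonzero. It therefore lies in the kernel of at most one $\ell_i$, and is a unit if it lies in one. ∎

## 5. The main term

*Proof of Proposition 4.1.* Fix $a\in\mathcal A$ and distinct primes $u_{ij}\in\mathcal U_j$, for $i\le k$ and $j\le r$. These primes are smaller than $w$ and do not divide $M\operatorname{Nm}a$. Let $\mathcal R$ be the set of primes $p\le w$ not dividing $M\operatorname{Nm}(a)\prod u_{ij}$. Let $Z(a,\mathbf u)$ be the sum of $\beta(b)$ over those $b$ for which
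$$u_{ij}\,\|\,\ell_i(ab)\ \text{ for all }i,j,\qquad p\nmid\prod_i\ell_i(ab)\ \text{ for all }p\in\mathcal R.$$

For such $b$, each quotient $\ell_i(ab)/\prod_ju_{ij}$ is congruent to $c_0$ modulo $M_0$. It is also rough, as we check at the primes $p\le w$ outside $\mathcal R$:

- Primes of $S$ do not divide $\ell_i(ab)$.
- If $p\mid\operatorname{Nm}a$, then $p$ is good and $ab$ is a nonzero non-unit modulo $p$. Hence $p\nmid\ell_i(ab)$.
- The prime $u_{ij}$ divides only one of the forms, and divides it exactly once.

It follows that
$$\mathcal S(g_0,\dots,g_0)\ge(\kappa/V)^k\sum_{a\in\mathcal A}\sum_{\mathbf u}Z(a,\mathbf u).\tag{5.1}$$

Let $d\le w^{O(1)}$ be coprime to $M\operatorname{Nm}a$, and hence to $q$. The weight $\beta$ is supported on units modulo $d$. By Lemma 3.5, each unit class has mass
$$\frac{Y'}{|(\mathcal O/d)^\times|}+O\big(Ye^{-(\log X)^{3/8}}\big),$$
where $Y'\asymp Y$ is independent of $d$. Multiplication by $a$ permutes these classes.

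For a good prime $p$ there are $(p-1)(p-\chi_K(p))$ units in $\mathcal O/p$. Each $\ell_i$ vanishes at $p-1$ of them, and these sets are disjoint. Among units, the condition $p\mid\prod_i\ell_i$ therefore has density
$$\delta(p)=\frac{k}{p-\chi_K(p)}<\frac12,$$
and the condition $p\,\|\,\ell_i$ has density
$$\frac{1-1/p}{p-\chi_K(p)}\ge\frac1{2p}.$$

Impose the conditions at the $u_{ij}$, and sieve by $\mathcal R$. The sieve has dimension $k$. The fundamental lemma, at a level equal to a sufficiently large fixed power of $w$, gives
$$Z(a,\mathbf u)\ge\frac{Y'}2\prod_{i,j}\frac1{2u_{ij}}\prod_{p\in\mathcal R}(1-\delta(p))-O\big(w^{O(1)}Ye^{-(\log X)^{3/8}}\big)\gg YV^k\prod_{i,j}\frac1{u_{ij}}.$$
Substituting in (5.1), we obtain
$$\mathcal S(g_0,\dots,g_0)\gg|\mathcal A|\,Y\prod_{j=1}^r(\log U_j)^{-k}\gg\frac{X^2}{(\log\log X)^{O(1)}}.\qquad∎$$

## 6. Gowers norms of bilinear functions

Fix a prime $P\asymp X$ exceeding a sufficiently large constant multiple of $X$. We regard functions supported on $[1,X]$ as functions on $\mathbb F_P$.

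**Lemma 6.1.** *Let $s\ge2$ be fixed, and let $10\le U\le X^{o(1)}$. Let $h$ be a real $1$-bounded function of the form*
$$h(n)=1_{[1,X]}(n)\sum_{u\in\mathcal U,\ u\mid n}\psi(n/u),\tag{6.1}$$
*where $\mathcal U$ is a set of integers in $(U,2U]$ and $|\psi|\le1$. Then*
$$\|h\|_{U^{s+1}}^{2^{s+3}}\ll U^{-1}+U^2(\log X)^2\,\|h\|_{U^s}^{\gamma},\qquad\gamma=(\log U)^{-O_s(1)}.$$

*Proof.* Put $\delta=\|h\|_{U^{s+1}}^{2^{s+1}}$. Let $\Omega$ be the cube $\{0,1\}^{s+1}$ with the vertices $0$ and $(1,0,\dots,0)$ removed. Define
$$D(n,n')=\mathbb E_{y_2,\dots,y_{s+1}}\prod_{\omega\in\Omega}h(n+\omega\cdot y),\quad\text{where }y_1=n'-n,$$
and put $D(n)=\mathbb E_{n'}h(n')D(n,n')$. Then
$$\delta=\mathbb E_n\,h(n)D(n)=\frac1P\sum_{m\le X/U}\psi(m)\sum_{\substack{u\in\mathcal U\\um\le X}}D(um).$$
Write $I(u,u')=[1,X/\max(u,u')]$. Cauchy–Schwarz in $m$ gives
$$\delta^2\le\mathbb E_{n_1,n_2}\,h(n_1)h(n_2)\cdot\frac1{UP}\sum_{u,u'\in\mathcal U}\ \sum_{m\in I(u,u')}D(um,n_1)D(u'm,n_2).$$
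A second application, in $(n_1,n_2)$, gives
$$\delta^4\le\frac1{(UP)^2}\sum_{u_1,\dots,u_4\in\mathcal U}\ \sum_{\substack{m\in I(u_1,u_2)\\m'\in I(u_3,u_4)}}\mathbb E_{n_1,n_2}\,D(u_1m,n_1)D(u_2m,n_2)D(u_3m',n_1)D(u_4m',n_2).\tag{6.2}$$
There are $O(U^3)$ quadruples with $u_1u_4=u_2u_3$. For each of them the inner sum is at most $(X/U)^2$, so together they contribute $O(1/U)$.

Now fix a quadruple with $u_1u_4\ne u_2u_3$, and expand the four copies of $D$. This produces $4|\Omega|$ linear forms with coefficients at most $2U$. The variables are $m,m',n_1,n_2$, together with a separate set $y_2,\dots,y_{s+1}$ for each copy. We claim that the $s$th powers of these forms are linearly independent over $\mathbb F_P$.

First consider one full cube. An identity
$$\sum_{\omega\in\{0,1\}^{s+1}} a_\omega(n+\omega\cdot y)^s=0$$
says that $(a_\omega)$ is orthogonal to every monomial in $\omega$ of degree at most $s$. These monomials span a subspace of codimension one in the functions on the cube. Hence $a_\omega$ is a constant multiple of $(-1)^{|\omega|}$.

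Next suppose that $R_1+R_2+R_3+R_4=0$, where $R_\nu$ is a linear combination of the $s$th powers in the $\nu$th copy. The variables $y_2,\dots,y_{s+1}$ of that copy occur nowhere else, so $R_\nu$ does not depend on them. Setting them equal to zero expresses $R_\nu$ in terms of the $s$th powers at the two removed vertices. We thus obtain a relation on the full cube. It follows that the coefficients of $R_\nu$ are $\lambda_\nu(-1)^{|\omega|}$ for some $\lambda_\nu$, and that $R_\nu=\lambda_\nu(n'^s-n^s)$ for the copy $D(n,n')$.

The original relation now reads
$$\lambda_1(n_1^s-u_1^sm^s)+\lambda_2(n_2^s-u_2^sm^s)+\lambda_3(n_1^s-u_3^sm'^s)+\lambda_4(n_2^s-u_4^sm'^s)=0.$$
Thus $\lambda_3=-\lambda_1$, $\lambda_4=-\lambda_2$, and
$$\lambda_1u_1^s+\lambda_2u_2^s=\lambda_1u_3^s+\lambda_2u_4^s=0.$$
The determinant $(u_1u_4)^s-(u_2u_3)^s$ is a nonzero integer of absolute value less than $P$. So every $\lambda_\nu$ vanishes, which proves the claim.

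Since $s\ge2$ and $n=(n+y_2)+(n+y_3)-(n+y_2+y_3)$, both $m$ and $m'$ are linear combinations of the forms. Theorem 3.2 and Remark 3.3 bound the inner sum in (6.2) by $O\big(P^2(\log P)^2\|h\|_{U^s}^\gamma\big)$. Summing over the $O(U^4)$ quadruples completes the proof. ∎

**Proposition 6.2.** *Let $h=(g-g_0)/(\log X)^{r+1}$. If $B$ is large enough, then $\|h\|_{U^{j+1}}\ll U_j^{-c}$ for $1\le j\le r$.*

*Proof.* For every $j$, the function $h$ is $1$-bounded and has the form (6.1) with $\mathcal U=\mathcal U_j$.

We begin with $j=1$. Write $U=U_1$ and $\widehat h(\alpha)=\sum_nh(n)e(\alpha n)$. By Dirichlet's approximation theorem, there is a reduced fraction $b/d$ with $d\le X/U$ and $|\alpha-b/d|\le U/(dX)$.

If $d\ge U$, Cauchy–Schwarz in (6.1) gives
$$|\widehat h(\alpha)|^2\ll X\sum_{|v|\le U}\min\Big(\frac XU,\frac1{\|\alpha v\|}\Big)\ll X\Big(\frac Ud+1\Big)\Big(\frac XU+d\log d\Big)\ll\frac{X^2\log X}U.$$

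If $d<U$, fix $u_1,\dots,u_r$ and split the remaining variable into classes modulo $d$. Partial summation and (4.1) give
$$\widehat h(\alpha)\ll U^{r+2}Xe^{-c\sqrt{\log X}}.$$

In either case $\widehat h(\alpha)\ll XU^{-1/3}$. By Parseval's identity, $\|h\|_{U^2}\ll U_1^{-1/6}$.

Now let $j\ge2$, and assume the result for $j-1$. Apply Lemma 6.1 with $s=j$ and $U=U_j$. If $B$ is large in terms of $k$, then
$$\|h\|_{U^j}^{\gamma}\ll\exp\big(-c(\log U_j)^{B-O_k(1)}\big)\ll U_j^{-5}.$$
Since $\log X\le U_j$, the lemma gives $\|h\|_{U^{j+1}}^{2^{j+3}}\ll U_j^{-1}$. ∎

## 7. The Type II estimate

*Proof of Proposition 4.2.* Put $G(z)=\prod_ig_i(\ell_i(z))$. Identify $\mathcal O$ with $\mathbb Z^2$, and write $b=z_0+Mx$. On the support of $\beta$, the variable $x$ lies in a box $\mathcal B$ of side $O(X/A)$ centred at the origin. By Cauchy–Schwarz,
$$|\mathcal S(g_1,\dots,g_k)|^2\ll(\log X)^2\frac{X^2}{A^2}\sum_{a,a'\in\mathcal A}\Big|\sum_{x\in\mathcal B}G(a(z_0+Mx))\,G(a'(z_0+Mx))\Big|.$$
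The inner sum involves $2k$ affine forms in $x$, with integer coefficients of size $O(A)$. Their values on $\mathcal B$ are $O(X)$, so our choice of $P$ allows us to evaluate the sum in $\mathbb F_P$.

Write $\ell_i(z)=\operatorname{Tr}(\tau_iz)$ with $\tau_i\in K^\times$. Two of the $2k$ linear parts are proportional only if $a'\in\mathbb Q\,a\tau_i/\tau_j$ for some $i,j$. No rational prime divides an element of $\mathcal A$, so this happens for $O(|\mathcal A|)$ pairs $(a,a')$. For each such pair, the inner sum is at most $(\log X)^{O(1)}X^2/A^2$.

For the other pairs, the $2\times2$ determinants of the linear parts are nonzero integers of size $O(A^2)$. The forms therefore remain pairwise non-proportional modulo $P$. By Lemma 3.1, Remark 3.3 and Proposition 6.2, the inner sum is at most
$$(\log X)^{O(1)}X^2\|h\|_{U^{2k-1}}\le(\log X)^{O(1)}X^2\|h\|_{U^{r+1}}\le(\log X)^{O(1)}X^2U_r^{-c}.$$
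Since $|\mathcal A|\ll A^2$ and $U_r^c\ge A^4$, we conclude that
$$|\mathcal S(g_1,\dots,g_k)|^2\ll(\log X)^{O(1)}X^4\big(A^{-2}+A^2U_r^{-c}\big)\ll X^4A^{-1}.\qquad∎$$

This completes the proof of Theorem 2.2.

To deduce Theorem B, identify $\mathbb Q^2$ with $K$ so that $Q$ is proportional to the norm and $\mathbf x_0$ corresponds to $1$. Take $\ell_i=L_i/L_i(\mathbf x_0)$, $z_0=1$, and a small cone around $1$. Choose $S$ and $M$ so that $M\mathcal O\subset\mathbb Z^2$.

---

## Part 2. Twists of rank zero

## 8. Preliminaries on descent

Write $d_2(E)=\dim_{\mathbb F_2}\operatorname{Sel}_2(E)$, which is an upper bound for the rank of $E(\mathbb Q)$. If $E(\mathbb Q)[2]=0$, Monsky's parity theorem [Mon] gives
$$W(E)=(-1)^{d_2(E)}.\tag{8.1}$$

We use the following results of Mazur and Rubin.

**Lemma 8.1** ([MR, Theorem 1.5, Corollary 3.4 and Lemma 3.6])**.** *Let $E/\mathbb Q$ satisfy $E(\mathbb Q)[2]=0$. Call a positive integer $m$ admissible if it is a square in $\mathbb Q_2$ and in $\mathbb Q_p$ for every prime $p$ of bad reduction.*

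1. *For each $\rho\in\{0,1\}$, some quadratic twist of $E$ has $d_2=\rho$.*
2. *If $m$ is admissible and $E(\mathbb Q_p)[2]=0$ for every $p\mid m$, then $d_2(E^m)=d_2(E)$.*
3. *Let $p$ be an admissible prime with $E[2]\subset E(\mathbb Q_p)$. If $\operatorname{Sel}_2(E)\to E(\mathbb Q_p)/2E(\mathbb Q_p)$ is onto, then $d_2(E^p)=d_2(E)-2$.*
4. *Let $c_1,c_2$ be cocycles representing distinct nonzero classes in $H^1(\mathbb Q,E[2])$. There is $\gamma\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$, trivial on $\mathbb Q(E[2])\mathbb Q^{\rm ab}$, for which $c_1(\gamma),c_2(\gamma)$ is a basis of $E[2]$.*

**Corollary 8.2.** *Let $E(\mathbb Q)[2]=0$ and $M_1\ge1$. There is a squarefree $n>0$, all of whose prime factors are congruent to $1$ modulo $M_1$, such that $d_2(E^n)\le1$ and $d_2(E^n)\equiv d_2(E)\pmod2$.*

*Proof.* If $d_2(E)\le1$, take $n=1$. Otherwise, apply (4) to two independent Selmer classes. Chebotarev's theorem gives an admissible prime $p\equiv1\pmod{M_1}$, split in $\mathbb Q(E[2])$, at whose Frobenius the two cocycles give a basis of $E[2]$. Evaluation at Frobenius identifies $E(\mathbb Q_p)/2E(\mathbb Q_p)$ with $E[2]$, so (3) applies. Replace $E$ by $E^p$ and repeat with a new prime. ∎

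## 9. Proof of Theorem A

*Proof of (1).* By Lemma 8.1(1) and (8.1), some twist $E^d$ has root number $(-1)^\rho$. Since $f$ has a simple rational root, it takes values in every square class of every $\mathbb Q_v$. By weak approximation, there is $t_0$ such that $f(t_0)/d$ is a nonzero square at $2$, at $\infty$, and at the bad primes of $E^d$. Twisting by such a number does not change the root number. ∎

*Proof of (2).* **Step 1: coordinates.** Homogenize $f$ to a binary form of even degree,
$$\Phi(x,y)=y^{2\lceil\deg f/2\rceil}f(x/y).$$
By hypothesis, $\Phi$ is a constant multiple of $L_1\cdots L_kQ^{\nu}$. Here $k\ge2$, the $L_i$ are pairwise non-proportional linear forms, $Q$ is an irreducible quadratic form, and $\nu\in\{0,1\}$. If $\nu=0$, choose $Q$ arbitrarily.

Let $K$ be the splitting field of $Q$. Identify $\mathbb Q^2$ with $K$ so that $Q$ is proportional to the norm and $(t_0,1)$ corresponds to $1$. Then
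$$\Phi(z)=f(t_0)\operatorname{Nm}(z)^\nu\prod_{i=1}^k\lambda_i(z),$$
where the $\lambda_i$ are linear forms with $\lambda_i(1)=1$. If $z$ corresponds to $(x,y)$, write $t(z)=x/y$. The numbers $f(t(z))$ and $\Phi(z)$ agree modulo squares.

Take $L=K\cdot\mathbb Q(E[2])$. Since $E(\mathbb Q)[2]=0$, there is an element $\sigma\in\operatorname{Gal}(L/\mathbb Q)$ of order three. It fixes $K$ and cyclically permutes the nonzero points of $E[2]$. With $\mathcal P$ and $M_0$ as in Setup 2.1, we have
$$E^d(\mathbb Q_p)[2]=0\qquad\text{for all }p\in\mathcal P\text{ and all }d.\tag{9.1}$$

**Step 2: a preliminary twist.** Let $S_0$ consist of the finite places of $\Sigma$, the primes of bad reduction of $E_{t_0}$, and the primes that are not good for the forms $\lambda_i$. Put $M_2=8M_0\prod_{p\in S_0}p$.

Choose a multiple $M_1$ of $M_2$, with all its prime factors in $S_0$, so divisible that $z\equiv1\pmod{M_1}$ implies
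$$\lambda_i(z)\in1+M_2\mathbb Z\quad\text{for all }i,\qquad |t(z)-t_0|_p<\varepsilon\quad\text{for all }p\in S_0.$$
By Corollary 8.2 and (8.1), there is a squarefree $n>0$, with all its prime factors congruent to $1$ modulo $M_1$, such that
$$d_2\big(E^{f(t_0)n}\big)=\rho.$$

**Step 3: local conditions.** Put
$$\ell_1=\lambda_1/n,\qquad\ell_i=\lambda_i\quad(i\ge2),\qquad m(z)=\operatorname{Nm}(z)^\nu\prod_i\ell_i(z),$$
so that $\Phi(z)=f(t_0)\,n\,m(z)$. Let $S=S_0\cup\{p:p\mid n\}$ and $M=M_1n^2$. Every prime outside $S$ is good for the $\ell_i$.

We choose $z_0$ by the Chinese remainder theorem, beginning with $z_0\equiv1\pmod{M_1}$. For $p\mid n$, take $z_0$ modulo $p$ to be a nonzero element of the kernel of $\lambda_1$. Since $p$ is good for the $\lambda_i$, the values $\operatorname{Nm}(z_0)$ and $\lambda_i(z_0)$ for $i\geq2$ are units at $p$.

As the lift of $z_0$ modulo $p^2$ varies, $\ell_1(z_0)$ takes every value modulo $p$, while the other factors of $m(z_0)$ stay fixed modulo $p$. Choose the lift so that $m(z_0)$ is a nonzero square modulo $p$. Since $n\equiv1\pmod{M_0}$, the element $z_0$ satisfies the conditions of Setup 2.1.

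Finally, let $\mathcal C$ be a small open cone around $1$ on which every $\ell_i$ is positive and $|t(z)-t_0|_\infty<\varepsilon$.

**Step 4: conclusion.** Let $z$ be an element supplied by Theorem 2.2. Then $m(z)$ is a positive integer whose prime factors all lie in $\mathcal P$. It is congruent to $1$ modulo $M_2$, and is a nonzero square modulo each prime dividing $n$. It is therefore admissible for $E^{f(t_0)n}$. By (9.1) and Lemma 8.1(2),
$$d_2(E_{t(z)})=d_2\big(E^{f(t_0)\,n\,m(z)}\big)=d_2\big(E^{f(t_0)n}\big)=\rho.$$

The rational number $t(z)$ satisfies the approximation conditions and has height $O(X)$. As no rational prime divides $z$, the value $t(z)$ determines $z$ up to sign. The required count follows from Theorem 2.2, after rescaling $X$ by a constant and increasing $C$.

Lastly, $\ell_1(z)\asymp X$ is squarefree and coprime to the other factors of $m(z)$. The squarefree part of $m(z)$ therefore tends to infinity with $X$, and the values $f(t(z))$ represent infinitely many square classes. ∎
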